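\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath,a4wide}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\db}{\bar\partial}
\newcommand{\Net}{\mathcal{N}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}
\numberwithin{equation}{section}

\title{Cheeger constants of random complex submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
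Ancona and Gayet recently gave a lower bound for the Cheeger constant of a random complex curve of degree $d$. Their bound tends to zero with $d$, which leaves open whether these curves form an expanding family, as random hyperbolic surfaces do. We prove that they do, and that the same is true in every dimension and codimension. With overwhelming probability, the Cheeger constant of a random $m$-dimensional complete intersection of large degree in an $n$-dimensional projective manifold lies, up to $o(1)$, between $m/n$ and $\sqrt{m/n}$ times that of the ambient manifold. For plane curves it lies between $1.06$ and $1.83$. The proof combines a division argument with a percolation estimate.
\end{abstract}

\section{Introduction}
\subsection{Motivation}
All smooth curves of degree $d$ in $\C P^2$ have the same genus and the same area. Their induced metrics can nevertheless be very different. A smoothing of a reducible curve, for example, can be cut into two large pieces along arbitrarily short loops. Such bottlenecks are measured by the Cheeger constant.

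\begin{definition}
The \emph{Cheeger constant} of a closed Riemannian manifold $M$ is
$$
h(M):=\inf_A\frac{\vol(\partial A)}{\min\{\vol(A),\vol(M\setminus A)\}},
$$
where $A$ runs over the nonempty proper open subsets with smooth boundary.
\end{definition}

We ask whether a \emph{typical} complex submanifold of large degree has bottlenecks. Let $X$ be a connected projective manifold of dimension $n\ge2$. Let $L\to X$ be a Hermitian holomorphic line bundle whose curvature $\Theta$ defines a K\"ahler form $\omega=\frac i2\Theta$, with Riemannian metric $g$. Fix $1\le r\le n-1$ and put $m=n-r$.

\begin{definition}
Let $s_1,\dots,s_r$ be independent standard complex Gaussian vectors in $H^0(X,L^d)$ with respect to the $L^2$ inner product, and let $s=(s_1,\dots,s_r)$. The \emph{random complete intersection} of degree $d$ is $Z_d=\{s=0\}$, equipped with the metric induced by $g$.
\end{definition}

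For large $d$, Bertini's theorem shows that $Z_d$ is almost surely smooth of complex dimension $m$. The basic example is $X=\C P^2$, $L=\mathcal O(1)$, $r=1$. Then $Z_d$ is the unitarily invariant random plane curve, and $g$ is the Fubini--Study metric in which lines have area $\pi$. The problem is the following.

\smallskip\noindent
{\bf Expansion:} Is there $c>0$ such that $h(Z_d)\ge c$ with probability tending to one as $d\to\infty$?

\subsection{Related work}
For Weil--Petersson random hyperbolic surfaces of large genus, Mirzakhani \cite{Mi} proved that the Cheeger constant stays bounded away from zero. In the algebraic model, the equidistribution of $Z_d$ goes back to Shiffman and Zelditch \cite{SZ}, and systoles were studied by Gayet \cite{Ga}.

The closest results are due to Ancona and Gayet. In \cite{AG1} they bounded the first Laplace eigenvalue of $Z_d$ from below by $\exp(-d^{C})$. They pointed out the contrast with hyperbolic surfaces and asked for an improvement. In \cite{AG2} they treated curves ($m=1$) and bounded $h(Z_d)$ from below by a negative power of $d$, using estimates for the systole and the curvature. To our knowledge this is the best available bound for the Cheeger constant.

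Two features make a uniform bound difficult. First, $Z_d$ contains thin necks, so an argument based on its worst local geometry loses powers of $d$. Second, eigenvalue estimates do not suffice. Buser's converse to Cheeger's inequality \cite{Bu} requires a lower bound on the Ricci curvature, and the average Gauss curvature of a plane curve is $-2(d-3)$.

\subsection{Contribution}
We answer the question in the affirmative and determine $h(Z_d)$ up to an explicit factor. The following is a special case of Theorem \ref{thm:main} and Section \ref{sec:plane}.

\begin{customthm}{A}
There is $c>0$ such that for every $\epsilon>0$ and all large $d$,
$$
\frac mn\,h(X)-\epsilon\ \le\ h(Z_d)\ \le\ \sqrt{\frac mn}\;h(X)+\epsilon
$$
with probability at least $1-e^{-c(\log d)^2}$. For random plane curves, $1.06\le h(Z_d)\le1.83$ with the same probability.
\end{customthm}

Theorem \ref{thm:main} also shows that $Z_d$ satisfies an isoperimetric inequality of real dimension $2n$, rather than $2m$, down to almost microscopic volumes. We do not prove that $h(Z_d)$ converges.

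Our division argument resembles an idea of Grohs and Rathmair \cite{GR}. In Gabor phase retrieval, the obstruction to stability is an undetermined relative phase between two parts of a signal. They control it by passing to a quotient of holomorphic functions, whose modulus governs the function itself. The division produces a logarithmic derivative. They bound it by a power of the radius, uniformly over a class of functions of Gaussian growth, and then absorb it.

We work with a zero set. If the zero set falls locally into two parts, we assign the signs $+1$ and $-1$ to them. Dividing by the defining function twice, we extend this sign to a function on a ball whose square is almost $1$, which is impossible. The logarithmic derivative again costs a power of the radius, and here it is absorbed by an exponential gain. The outcome is deterministic. For hypersurfaces it reads as follows, where $\B_R\subset\C^n$ is the ball of radius $R$ about the origin.

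\begin{customthm}{B}
Let $n\ge2$, $a\ge1$ and $R\ge R_0(n,a)$. Let $p:\B_{10R}\to\C$ be holomorphic with
$$
R^{-a}\le(|p(z)|+|dp(z)|)\,e^{-|z|^2/2}\le R^a .
$$
Then all zeros of $p$ in $\B_{5R}$ lie in one connected component of $\{p=0\}\cap\B_{8R}$.
\end{customthm}

The general version is Theorem \ref{thm:conn}. Because only polynomial bounds are required, its hypotheses fail so rarely that the failures do not percolate. Every cut of $Z_d$ can then be replaced by a cut of $X$ of comparable size. A calibration argument gives the constant $m/n$.

Several ingredients are borrowed. Theorem B is a local, quantitative form of the classical proof that ample divisors are connected, which uses vanishing theorems for negative bundles. Its hypothesis is a weak form of Donaldson's transversality \cite{Do}. The division uses H\"ormander's Koszul complex method \cite{Ho} in Andersson's formalism \cite{An}. The coarse graining follows the approach to isoperimetry on percolation clusters in \cite{MR,Ba,Pe}.

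\subsection{Preliminaries and Notation}
For a linear map $w:\C^n\to\C^r$, let $\nu(w)$ be the smallest of its $r$ singular values. Euclidean balls are written $\B(z,t)$. Constants $c,C>0$ may change from line to line and never depend on $d$.

From Section \ref{sec:prob} on, all norms, distances and derivatives refer to the \emph{rescaled} metric $d\cdot g$, with K\"ahler form $\omega_d=d\cdot\omega$, unless stated otherwise. We write $B(x,t)$ for its balls, $dx$ for its volume on $X$, and $\sigma$ for its volume on $Z=Z_d$, regarded as a measure on $X$. Balls of radius $t$ up to the diameter have volume comparable to $t^{2n}$. The symbols $h(X)$ and $h(Z)$ always refer to $g$, so the rescaled Cheeger constants are $h(X)/\sqrt d$ and $h(Z)/\sqrt d$. We put
$$
\ell=(\log d)^{2r},\qquad \theta=\frac{n!}{m!\,\pi^r},\qquad u^\sharp(x)=\sup_{B(x,2)}|u| .
$$
For $A\subset Z$ open with smooth boundary, $P(A;V)$ is the $(2m-1)$-volume of $\partial A\cap V$, and $P(A)=P(A;X)$. We use the following standard facts.

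\begin{enumerate}
\item[(F1)] $h(M)=\inf_\varphi\int|\nabla\varphi|\big/\inf_{c\in\R}\int|\varphi-c|$, where $\varphi$ is smooth and nonconstant \cite{Ch}.

\item[(F2)] Let $\Pi$ be the orthogonal projection onto $TZ$, and let $\dv_ZV=\tr(\Pi\nabla V)$ for a vector field $V$ on $X$. Complex submanifolds are minimal, so $\int_Zu\dv_ZV\,d\sigma=-\int_Z\langle\nabla u,V\rangle\,d\sigma$ for $u$ of bounded variation on $Z$.

\item[(F3)] Normalize the $L^2$ product with $dx$, which does not affect $Z$, and let $J(x)=(s(x),\nabla s(x))$. For large $d$, the covariance of $J(x)$ has its eigenvalues in $[c,C]$ \cite{BSZ}. The covariance of $J(x)$ with $J(y)$ has norm at most $Ce^{-c\dist(x,y)}$ \cite{MM}.

\item[(F4)] Around each $x\in X$ there are holomorphic coordinates $z$ and a holomorphic frame of $L^d$ of squared norm $e^{-\phi(z)}$ with the following property. As $d\to\infty$, the rescaled metric tends to the Euclidean metric and $\phi$ tends to $|z|^2$, smoothly on bounded sets and uniformly in $x$.
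\end{enumerate}

\section{On the connectedness of zero sets of holomorphic maps}\label{sec:conn}
This section takes place in $\C^n$ and involves no randomness. Its goal is the following theorem.

\begin{theorem}\label{thm:conn}
Let $1\le r<n$, $a\ge1$ and $R\ge R_0(n,a)$. Let $p:\B_{10R}\to\C^r$ be holomorphic with
\begin{equation}\label{eq:hyp}
|p(z)|\le R^ae^{|z|^2/2},\qquad |p(z)|+\nu(dp(z))\ge R^{-a}e^{|z|^2/2}.
\end{equation}
Then $Y=\{p=0\}$ meets $\B(z,R/2)$ for every $z\in\B_{5R}$, and $Y\cap\B_{5R}$ lies in one connected component of $Y\cap\B_{8R}$.
\end{theorem}

We first record the small-scale consequences of \eqref{eq:hyp}. Cauchy's estimates on balls of radius $1/R$ give $|d^kp|\le CR^{a+k}e^{|z|^2/2}$ on $\B_{9R}$ for $k=1,2$. Put $t=R^{-2a-4}$. For large $R$, the implicit function theorem gives two statements.
\begin{enumerate}
\item[(G1)] For $y\in Y\cap\B_{8R}$ there is a set $\Delta(y)$ with $Y\cap\B(y,10t)\subset\Delta(y)\subset Y\cap\B(y,1)$ which is a $1$-Lipschitz graph over the ball of radius $10t$ in $T_yY$.
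\item[(G2)] If $z\in\B_{8R}$ and $\dist(z,Y)\ge t/4$, then $|p(z)|\ge R^{-3a-5}e^{|z|^2/2}$.
\end{enumerate}
Indeed, if the inequality in (G2) fails, then $\nu(dp(z))\ge\frac12R^{-a}e^{|z|^2/2}$, and Newton's iteration finds a zero within distance $4R^{-2a-5}<t/4$ of $z$.

\subsection{A weighted $\db$ estimate}
Division by $p$ produces objects of Gaussian decay. For a form $v$ we therefore put $|v|_j=|v|e^{j|z|^2/2}$.

\begin{lemma}\label{lem:dbar}
Let $1\le j\le r$ and $0\le q\le n-1$. Let $\B'\subset\B$ be concentric balls whose radii differ by $T\ge2$. Let $v$ be a smooth $(0,q)$-form on $\B$ with $|v|_j\le\alpha$ and $|\db v|_j\le\beta$. Then there is a smooth $(0,q-1)$-form $u$, equal to zero if $q=0$, such that
$$
|u|_j\le C\alpha\quad\text{and}\quad|v-\db u|_j\le C(\beta+e^{-T}\alpha)\qquad\text{on }\B'.
$$
The constant depends only on $n$.
\end{lemma}

\begin{proof}
Multiply all forms by $e^{j|z|^2/2}$. Then $|\cdot|_j$ becomes the usual norm, and $\db$ becomes
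$$
\mathsf d=\sum_kd\bar z_k\wedge b_k,\qquad b_k=\partial_{\bar z_k}-\tfrac j2z_k .
$$
Declare the forms $d\bar z_I$ orthonormal. Since $[b_k^*,b_l]=j\delta_{kl}$, the operator $\Box=\mathsf d\mathsf d^*+\mathsf d^*\mathsf d$ acts on the coefficients of $(0,q)$-forms as $\mathcal L+j(n-q)$, where $\mathcal L=\sum_kb_kb_k^*$. By Mehler's formula, $e^{-\tau\mathcal L}$ has the kernel
$$
\Big(\frac{j}{\pi(1-e^{-j\tau})}\Big)^n\exp\Big(-\frac j2\coth\Big(\frac{j\tau}2\Big)|z-\zeta|^2+ij\operatorname{Im}(\bar z\cdot\zeta)\Big).
$$
Applying $b_k$ or $b_k^*$ multiplies this kernel by a factor of modulus at most $C(1+\tau^{-1})|z-\zeta|$.

On forms of degree at most $n-1$ we have $\Box\ge1$, with inverse $\int_0^\infty e^{-\tau\Box}d\tau$. Define $H=\Box^{-1}\mathsf d^*$ on forms of degree $1,\dots,n$, and $H=0$ on functions. Integrating the kernel in $\tau$ gives
$$
|H(z,\zeta)|\le C|z-\zeta|^{1-2n}e^{-|z-\zeta|^2/8}.
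$$
Since $\mathsf d$ commutes with $\Box$, every compactly supported smooth form $w$ of degree at most $n-1$ satisfies $w=\mathsf dHw+H\mathsf dw$.

Choose a cutoff $\chi$ supported in $\B$, with $|\nabla\chi|\le C$, which equals $1$ at distance at least $1$ from $\partial\B$. Put $u=H(\chi v)$. On $\B'$ we have
$$
v-\mathsf du=H(\chi\,\mathsf dv)+H(\db\chi\wedge v).
$$
The support of $\db\chi$ has distance at least $T-1$ from $\B'$, so both estimates follow from the kernel bound.
\end{proof}

\subsection{Division by the defining map}
Consider the exterior algebra over the smooth functions with odd generators $e_1,\dots,e_r$ and $d\bar z_1,\dots,d\bar z_n$. A monomial with $j$ factors $e_i$ and $q$ factors $d\bar z_k$ has \emph{degree} $q-j$. We write $\Phi_j$ for the part of $\Phi$ with exactly $j$ factors $e_i$, and we put $\|\Phi\|=\sum_j|\Phi_j|_j$.

Let $\delta$ be the odd derivation with $\delta e_i=p_i$ which annihilates functions and the $d\bar z_k$. As $p$ is holomorphic, $D=\db+\delta$ is an odd derivation of degree one with $D^2=0$.

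Call $\Phi$ \emph{moderate} on a set if $\|\Phi\|\le R^C$ there, and \emph{negligible} if $\|\Phi\|\le R^Ce^{-R/(10r)}$. The exponent $C$ depends only on $n$ and $a$, and it will be increased finitely many times. Both classes are preserved by multiplication with moderate elements and, by \eqref{eq:hyp}, by $\delta$.

Outside $Y$ define
$$
\gamma=\sum_i\frac{\bar p_i}{|p|^2}\,e_i,\qquad U=\gamma\,(1+\db\gamma)^{-1}=\sum_{k=0}^{r-1}\gamma\,(-\db\gamma)^k .
$$
Since $D\gamma=1+\db\gamma$, the element $U$ has degree $-1$ and satisfies $DU=1$. For $r=1$ it is simply $e_1/p$. We have
$$
\|\gamma\|\le C\,\frac{e^{|z|^2/2}}{|p|},\qquad\|\db\gamma\|\le C\,\frac{|dp|}{|p|}\cdot\frac{e^{|z|^2/2}}{|p|}.
$$
By (G2), $U$ is therefore moderate on $\{z\in\B_{8R}:\dist(z,Y)\ge t/4\}$.

\begin{lemma}\label{lem:descent}
Let $\B\subset\B_{8R}$ be a ball of radius at least $R/4$, and let $\B'$ be the concentric ball whose radius is smaller by $R/10$. Let $\Phi$ be smooth and moderate on $\B$, of degree $k\in\{0,-1\}$, with $(D\Phi)_j$ negligible for all $j\ge1$. Then the following hold on $\B'$.
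\begin{enumerate}
\item[(i)] There is a smooth moderate $\Psi$ of degree $k-1$ such that $\Phi-D\Psi$ is moderate and $(\Phi-D\Psi)_j$ is negligible for all $j\ge1$.
\item[(ii)] If $k=-1$, then $(D\Phi)_0$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat $j=r,r-1,\dots,1$ in turn. Suppose that $\Phi$ is moderate and that $\Phi_i$ is negligible for $i>j$. Then $\db\Phi_j=(D\Phi)_j-\delta\Phi_{j+1}$ is negligible. The coefficients of $\Phi_j$ are $(0,j+k)$-forms, and $0\le j+k\le r\le n-1$. Lemma \ref{lem:dbar} with $T=R/(10r)$ gives a moderate $\Psi_j$ such that $\Phi_j-\db\Psi_j$ is negligible on a ball whose radius is smaller by $T$.

Replace $\Phi$ by $\Phi-D\Psi_j$. This makes the $j$-th part negligible, changes the $(j-1)$-st part by the moderate term $\delta\Psi_j$, and leaves $D\Phi$ unchanged. After $r$ steps we obtain (i) with $\Psi=\sum_j\Psi_j$.

An element of degree $-1$ has no part with $j=0$. Hence for $k=-1$ we have $(D\Phi)_0=\delta\big((\Phi-D\Psi)_1\big)$, which proves (ii).
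\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conn}]
Suppose that $Y$ misses $\B(z,R/2)$. Then $U$ is moderate on $\B(z,R/4)$ and $DU=1$. By Lemma \ref{lem:descent}(ii) the constant $1$ is negligible, which is false for large $R$. This proves the first assertion.

For the second, suppose that $Y\cap\B_{8R}$ is the disjoint union of relatively open sets $Y_+$ and $Y_-$, both of which meet $\B_{5R}$.

\smallskip\noindent{\bf Step 1: Extending the sign.}
By (G1), the sets $Y_\pm\cap\B_{7R}$ have distance at least $10t$ from each other. Choose a smooth $f:\C^n\to[-1,1]$ with $|\nabla f|\le C/t$ which equals $\pm1$ on the $t$-neighbourhood of $Y_\pm\cap\B_{7R}$. On $\B_{6R}$ put
$$
\Phi=f-U\,\db f .
$$
This element is smooth, moderate and of degree zero, and $D\Phi=\db f-\db f=0$. Within distance $t$ of $Y$ it equals $\pm1$.

Take $\Psi$ from Lemma \ref{lem:descent}(i), and put $\Phi'=\Phi-D\Psi$ on $\B_{5.9R}$. Then $D\Phi'=0$, and $\Phi'_j$ is negligible for $j\ge1$. The function $F=\Phi'_0=f-\delta\Psi_1$ is moderate. Since $\delta\Psi_1$ vanishes on $Y$, we have $F=\pm1$ on $Y_\pm$.

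\smallskip\noindent{\bf Step 2: The square of the extension.}
The element $\Phi^2-1$ vanishes within distance $t$ of $Y$, so we may divide again. Put
$$
\Xi=U(\Phi^2-1)-\Psi(\Phi+\Phi').
$$
It is smooth, moderate and of degree $-1$. As $\Phi$ and $\Phi'$ are even and $D$-closed,
$$
D\Xi=\Phi^2-1-(\Phi-\Phi')(\Phi+\Phi')=\Phi'^2-1 .
$$
The parts of $D\Xi$ with $j\ge1$ are negligible, and $(D\Xi)_0=F^2-1$. By Lemma \ref{lem:descent}(ii), $|F^2-1|<1$ on $\B_{5R}$ for large $R$. Thus $\operatorname{Re}F$ has no zero on this ball. But $F$ is continuous and takes both values $\pm1$ there, a contradiction.
\end{proof}

\section{On the distribution of zeros and of bottlenecks}\label{sec:prob}
We now return to $X$ and use the rescaled metric. This section contains the two probabilistic inputs of the proof.

\subsection{Volume and tangent planes}
The Poincar\'e--Lelong formula plays the role that the Poisson--Jensen formula has in \cite{GR}. The argument is a localized form of that in \cite{SZ}.

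\begin{proposition}\label{prop:equi}
For large $d$, the following holds with probability at least $1-e^{-c(\log d)^2}$. We have $\sigma(B(x,1))\le C\ell$ for all $x\in X$, and every smooth section $E$ of $\operatorname{End}_\R(TX)$ satisfies
\begin{equation}\label{eq:equi}
\Big|\int_Z\tr(\Pi E)\,d\sigma-\theta\,\frac mn\int_X\tr E\,dx\Big|\le C\ell\int_X(\nabla^2E)^\sharp\,dx .
\end{equation}
In particular, taking $E=u\cdot\mathrm{Id}$ for a smooth function $u$,
\begin{equation}\label{eq:equi0}
\Big|\int_Zu\,d\sigma-\theta\int_Xu\,dx\Big|\le C\ell\int_X(\nabla^2u)^\sharp\,dx .
\end{equation}
\end{proposition}

\begin{proof}
Let $Y_0=X$ and $Y_j=\{s_1=\dots=s_j=0\}$. These are almost surely smooth. Let $\sigma_j$ be their volume measures and $v_j=\sup_x\sigma_j(B(x,1))$. Cover $X$ by $O(d^n)$ unit balls $B_i$ with bounded overlap.

The section $s_j$ is independent of $Y_{j-1}$, and (F3) gives
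$$
\mathbb E\,e^{|\log|s_j(y)||}\le\mathbb E\big(|s_j(y)|+|s_j(y)|^{-1}\big)\le C .
$$
Condition on $Y_{j-1}$ and apply the inequalities of Jensen and Markov. Outside an event of probability $Cd^ne^{-(\log d)^2}$ we obtain
$$
\int_{B_i}\big|\log|s_j|\big|\,d\sigma_{j-1}\le(\log d)^2\,\sigma_{j-1}(B_i)\qquad\text{for all }i,j .
$$
For a smooth form $\varphi$ of bidegree $(n-j,n-j)$, the Poincar\'e--Lelong formula on $Y_{j-1}$ now gives
$$
\Big|\int_{Y_j}\varphi-\frac1\pi\int_{Y_{j-1}}\omega_d\wedge\varphi\Big|
=\frac1\pi\Big|\int_{Y_{j-1}}\log|s_j|\;\partial\db\varphi\Big|
\le C(\log d)^2\,v_{j-1}\int_X(\nabla^2\varphi)^\sharp dx .
$$
Taking $\varphi=\chi\,\omega_d^{n-j}$ with a cutoff $\chi$ at unit scale shows that $v_j\le C(\log d)^2v_{j-1}$. Hence $v_j\le C(\log d)^{2j}$. Since $\omega_d$ is parallel, iterating the last display gives, for $\varphi$ of bidegree $(m,m)$,
\begin{equation}\label{eq:current}
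\Big|\int_Z\varphi-\pi^{-r}\int_X\omega_d^r\wedge\varphi\Big|\le C\ell\int_X(\nabla^2\varphi)^\sharp dx .
\end{equation}

Both traces in \eqref{eq:equi} depend only on the symmetric complex-linear part of $E$. Let $\beta$ be the real $(1,1)$-form associated with this part, normalized so that $\mathrm{Id}$ corresponds to $\omega_d$. On a complex $k$-plane with orthogonal projection $\Pi'$, the form $\beta\wedge\omega_d^{k-1}/(k-1)!$ equals $\frac12\tr(\Pi'E)$ times the volume form. Apply \eqref{eq:current} to $\varphi=2\beta\wedge\omega_d^{m-1}/(m-1)!$, using this identity for $k=m$ and $k=n$. Since $\pi^{-r}(n-1)!/(m-1)!=\theta m/n$, we obtain \eqref{eq:equi}.
\end{proof}

\subsection{Good points}
Let $R$ be a large constant, to be fixed below, and put $M=R^{n+2}$ and $\eta=M^{-n-1}$. Let $\Net$ be a maximal $R$-separated subset of $X$. Two points of $\Net$ are \emph{adjacent} if their distance is at most $2R$. For $b\ge1$, a ball of radius $bR$ contains at most $Cb^{2n}$ points of $\Net$, with $C$ independent of $R$.

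\begin{definition}
A point $x\in\Net$ is \emph{good} if $|s|\le M$ on $B(x,12R)$ and $|s|+\nu(\nabla s)\ge\eta$ on $B(x,11R)$. Otherwise it is \emph{bad}.
\end{definition}

\begin{lemma}\label{lem:local}
For every sufficiently large $R$ there are $c_0,C_0>0$ such that the following holds for large $d$. If $x$ is good, then $\sigma(B(y,R))\ge c_0$ for all $y\in B(x,3R)$, and every open $A\subset Z$ with smooth boundary satisfies
\begin{equation}\label{eq:local}
\min_{\lambda\in\{0,1\}}\int_{B(x,4R)}|1_A-\lambda|\,d\sigma\le C_0\,P(A;B(x,11R)).
\end{equation}
\end{lemma}

\begin{proof}
In the chart and frame of (F4), $s$ is represented by a holomorphic map $p:\B_{10R}\to\C^r$, and $\nabla s$ by $dp-p\,\partial\phi$. Since $|\partial\phi|\le CR$, the hypothesis \eqref{eq:hyp} holds with $a=(n+1)(n+2)+2$. The volume bound follows from the first assertion of Theorem \ref{thm:conn} and (G1).

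Let $Y'$ be the component of $Y\cap\B_{8R}$ containing $Y\cap\B_{5R}$, and hence $Z\cap B(x,4R)$. Choose a maximal $t$-separated set $\{y_i\}\subset Y'$. Its cardinality is bounded in terms of $R$. The sets $Y'\cap\B(y_i,t)$ form an open cover of the connected set $Y'$, so their intersection graph is connected.

If the sets with indices $i$ and $k$ share a point $y$, then $\Delta(y_i)\cap\Delta(y_k)$ contains $Y\cap\B(y,t)$, which has volume at least $ct^{2m}$ by (G1). Each $\Delta(y_i)$ is uniformly bi-Lipschitz to a Euclidean ball and so supports an $L^1$ Poincar\'e inequality. Comparing the means along chains in the intersection graph gives
$$
\inf_{c\in\R}\int_{Y'}|u-c|\,d\sigma\le C_0\int_{Z\cap B(x,11R)}|\nabla u|
$$
for $u$ of bounded variation. For $u=1_A$ this implies \eqref{eq:local}.
\end{proof}

\begin{proposition}\label{prop:peierls}
For every sufficiently large $R$ and all large $d$, the following holds with probability at least $1-e^{-c(\log d)^2}$. In every connected subset of $\Net$ with at least $(\log d)^2$ points, at least half of the points are good.
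\end{proposition}

\begin{proof}
In this proof the constants do not depend on $R$.

\smallskip\noindent{\bf Step 1: Detecting a bad point.}
For a jet $w=(w_0,w_1)$ define
$$
\psi(w)=M^{-2}|w_0|^2+(M/\eta)^{2n}\,1_{\{|w_0|+\nu(w_1)\le2\eta\}} .
$$
We claim that every bad point $x$ satisfies
\begin{equation}\label{eq:detect}
\int_{B(x,13R)}\psi(J(y))\,dy\ge c .
\end{equation}
If $|s|>M$ somewhere in $B(x,12R)$, this follows from the sub-mean value inequality on a unit ball. Otherwise Cauchy's estimates show that $|s|+\nu(\nabla s)$ is $CM$-Lipschitz on $B(x,11R+1)$. This function is smaller than $\eta$ at some point of $B(x,11R)$, and hence smaller than $2\eta$ on a ball of radius $c\eta/M$. This gives \eqref{eq:detect} again.

If $\nu(w_1)\le2\eta$, then some row of $w_1$ is within $2\sqrt r\,\eta$ of the span of the other rows. For a Gaussian matrix this has probability at most $C\eta^{2(n-r+1)}$. The condition $|w_0|\le2\eta$ contributes a factor $C\eta^{2r}$. Therefore
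$$
\int\psi(w)e^{-c|w|^2}dw\le C(M^{-2}+M^{2n}\eta^2)\le CM^{-2}.
$$

\noindent{\bf Step 2: Several bad points.}
Let $x_1,\dots,x_k\in\Net$ have mutual distances at least $30R$, and let $y_i\in B(x_i,13R)$. The $y_i$ are $4R$-separated. By (F3) and the volume growth of balls, the off-diagonal blocks in each row of the covariance matrix of $(J(y_1),\dots,J(y_k))$ have total norm at most $Ce^{-cR}$. For large $R$ the eigenvalues of this matrix thus lie in a fixed interval $[c,C]$, independent of $k$. The joint density is then at most $\prod_iCe^{-c|w_i|^2}$.

Multiply the inequalities \eqref{eq:detect} and take expectations. For large $R$ this gives
$$
\mathbb P(x_1,\dots,x_k\text{ are all bad})\le(CR^{2n}M^{-2})^k=(CR^{-4})^k\le R^{-k}.
$$

\noindent{\bf Step 3: Counting connected sets.}
The graph $\Net$ has bounded degree, so it has at most $Cd^nC^k$ connected subsets of size $k$. If more than half of the points of such a set are bad, then it has a $30R$-separated subset of at least $k/C$ bad points. There are at most $2^k$ choices for this subset. The exceptional probability is thus at most
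$$
Cd^n\sum_{k\ge(\log d)^2}\big(2CR^{-1/C}\big)^k .
$$
It remains to take $R$ so large that $2CR^{-1/C}\le e^{-1}$.
\end{proof}

From now on $R$ is fixed so that Lemma \ref{lem:local} and Proposition \ref{prop:peierls} apply, and constants may depend on it. Let $\mathcal E_d$ be the event on which the conclusions of Propositions \ref{prop:equi} and \ref{prop:peierls} both hold. The rest of the paper is deterministic.

\section{Isoperimetry of random submanifolds}
\subsection{From cuts of $Z$ to cuts of $X$}
The next proposition replaces a subset of $Z$ by a smoothed subset of $X$. It is essential that no factor $\ell$ appears in (i).

\begin{proposition}\label{prop:cut}
Let $d$ be large and suppose that $\mathcal E_d$ holds. For every open $A\subset Z$ with smooth boundary there is a smooth $F:X\to[0,1]$ with $|\nabla F|+|\nabla^2F|\le C$ such that
\begin{enumerate}
\item[(i)] $F$ takes only the values $0$ and $1$ outside a union $S$ of at most $CP(A)$ closed balls of radius $R+1$;
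\item[(ii)] $\int_Z|1_A-F|\,d\sigma\le C\ell\,P(A)$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf Step 1: Labels.}
Call $x\in\Net$ \emph{quiet} if it is good and $P(A;B(x,11R))\le c_0/(4C_0)$, and \emph{defective} otherwise. By Lemma \ref{lem:local}, a quiet point has a label $\lambda_x\in\{0,1\}$ with
\begin{equation}\label{eq:label}
\int_{B(x,4R)}|1_A-\lambda_x|\,d\sigma\le C_0P(A;B(x,11R))\le c_0/4 .
\end{equation}
Suppose that $x,x'$ are quiet and $y\in B(x,2R)\cap B(x',2R)$. The ball $B(y,R)$ lies in both $B(x,4R)$ and $B(x',4R)$, and it has measure at least $c_0$. Hence $\lambda_x=\lambda_{x'}$. The labels therefore define a locally constant function $\lambda$ on the union of the balls $B(x,2R)$ with $x$ quiet.

Let $\mathcal D$ be the union of the closed balls of radius $R$ about the defective points. Every point in the closure of $X\setminus\mathcal D$ is within distance $R$ of a quiet point, so $\lambda$ is defined near it.

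The components of $\mathcal D$ correspond to the connected clusters of defective points. Call a component \emph{large} if its cluster has at least $(\log d)^2$ points, and \emph{small} otherwise. By bounded overlap, at most $CP(A)$ points are both good and defective. By Proposition \ref{prop:peierls}, such points make up at least half of each large cluster. So the union $\mathcal D_L$ of the large components consists of at most $CP(A)$ balls. Let $S$ be its closed $1$-neighbourhood.

\smallskip\noindent{\bf Step 2: Filling the small components.}
A small component $K$ has diameter at most $C(\log d)^2$, while the injectivity radius is of order $\sqrt d$. Thus $K$ lies in an open geodesic ball of radius $C(\log d)^2$, which is homeomorphic to $\R^{2n}$. Let $\hat K$ be the union of $K$ with the relatively compact components of its complement in this ball.

For a compact connected subset of $\R^{2n}$, the boundary of the unbounded complementary component is connected (the Phragm\'en--Brouwer theorem \cite[Ch.~II]{Wi}). Hence $\partial\hat K$ is connected. It lies in the closure of $X\setminus\mathcal D$, since distinct components of $\mathcal D$ have positive distance. So $\lambda$ has a constant value $\lambda_K$ on $\partial\hat K$.

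Any two of the compact sets $\hat K$ are nested or disjoint. We keep only the maximal ones. Define $\lambda'=\lambda_K$ on each maximal $\hat K$. Outside these sets, define $\lambda'=\lambda$ on $X\setminus\mathcal D$ and $\lambda'=0$ on $\mathcal D_L$. The definitions agree across each $\partial\hat K$, so $\lambda'$ is locally constant on $X\setminus\mathcal D_L$.

Let $F$ be the average of $\lambda'$ against a smooth probability kernel supported at distances less than $1$. Then $F$ has bounded derivatives, and $F=\lambda'$ outside $S$. This proves (i).

\smallskip\noindent{\bf Step 3: The error.}
By Proposition \ref{prop:equi}, the set $S$ contributes at most $\sigma(S)\le C\ell P(A)$ to the integral in (ii). A point outside $S$ and outside all $\hat K$ lies in $B(x,R)$ for a quiet $x$, and $F=\lambda_x$ at that point. Summing \eqref{eq:label} shows that these points contribute at most $CP(A)$.

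It remains to treat a maximal $\hat K$. Let $N_K$ be its $12R$-neighbourhood, and put
$$
\chi=\max\{0,1-\dist(\cdot,\hat K)\},\qquad u=\chi\,|1_A-\lambda_K| .
$$
A point with $0<\dist(\cdot,\hat K)\le1$ is within distance $1$ of $\partial\hat K$. It therefore lies in $B(x,4R)$ for a quiet $x$ with $\dist(x,\hat K)\le R$ and $\lambda_x=\lambda_K$. By \eqref{eq:label},
$$
\int_Z|\nabla u|\le P(A;N_K)+\int_{\{0<\dist(\cdot,\hat K)\le1\}}|1_A-\lambda_K|\,d\sigma\le CP(A;N_K).
$$
Let $\rho$ be the distance from a point of $K$, and let $V=\rho\nabla\rho$. On the support of $u$ we have $|V|\le C(\log d)^2$ and $\nabla V\ge\frac12\mathrm{Id}$, so that $\dv_ZV\ge1$. By (F2),
$$
\int_{\hat K}|1_A-\lambda_K|\,d\sigma\le\int_Zu\dv_ZV\,d\sigma\le C(\log d)^2P(A;N_K).
$$
If $z\in N_K\setminus\hat K$, then a point of the cluster of $K$ lies within distance $13R$ of $z$. The clusters are disjoint, so the sets $N_K$ have bounded overlap. Summing over the maximal $\hat K$ completes the proof of (ii).
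\end{proof}

\subsection{The main result}
\begin{theorem}\label{thm:main}
There are constants $c,C>0$ and a sequence $\epsilon_d\to0$, depending only on $X$, $L$ and $r$, such that for all large $d$ the following holds with probability at least $1-e^{-c(\log d)^2}$. First,
\begin{equation}\label{eq:main}
\frac mn\,h(X)-C\,\frac{(\log d)^{2r}}{d^{1/4}}\ \le\ h(Z_d)\ \le\ \sqrt{\frac mn}\;h(X)+\epsilon_d .
\end{equation}
Second, with volumes taken in the metric $g$, every open $A\subset Z_d$ with smooth boundary and $v=\vol(A)/\vol(Z_d)\le\frac12$ satisfies
\begin{equation}\label{eq:profile}
\frac{\vol(\partial A)}{\vol(Z_d)}\ge c\,\min\Big\{v^{1-\frac1{2n}},\ \frac{\sqrt d}{(\log d)^{2r}}\,v\Big\}.
\end{equation}
\end{theorem}

\begin{proof}
We work on $\mathcal E_d$. Fix $A$, take $F$ from Proposition \ref{prop:cut}, and write
$$
P=P(A),\qquad\mu=\min\{\sigma(A),\sigma(Z\setminus A)\}.
$$

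\noindent{\bf Step 1: The isoperimetric inequality.}
The derivatives of $F$ are bounded and vanish outside $S$. Hence
\begin{equation}\label{eq:F}
\int_X\big((\nabla F)^\sharp+(\nabla^2F)^\sharp\big)dx\le CP .
\end{equation}
Apply \eqref{eq:equi0} to $F$ and to $1-F$, and use both parts of Proposition \ref{prop:cut}. This gives
\begin{equation}\label{eq:mu}
\mu\le\theta\min\big\{\vol\{F=0\},\vol\{F=1\}\big\}+C\ell P .
\end{equation}
The Sobolev inequality $\inf_c\|F-c\|_{2n/(2n-1)}\le C\|\nabla F\|_1$ on $X$ is invariant under rescaling. With \eqref{eq:F} and \eqref{eq:mu} it yields
$$
\mu\le CP^{\frac{2n}{2n-1}}+C\ell P .
$$
Since $\sigma(Z)=\theta\vol(X)$ is comparable to $d^n$, this is \eqref{eq:profile} in rescaled form.

\smallskip\noindent{\bf Step 2: Calibration.}
Put $\tau=d^{1/4}$. Let $Q$ be the heat operator of the Hodge Laplacian of $X$ at time $\tau^2$, acting on functions and on vector fields, which we identify with $1$-forms. It is self-adjoint and commutes with the gradient and the divergence. In the metric $g$ it is the heat operator at time $d^{-1/2}$.

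Let $W$ be a smooth vector field with $|W|\le1$, and put $V=QW$. Bochner's formula and the standard short-time estimates on the fixed manifold $(X,g)$ give
$$
|V|\le1+Cd^{-1/2},\qquad|\nabla^kV|\le C\tau^{-k}\quad(k=1,2,3).
$$
Let $\bar F$ be the mean of $F$ on $X$. By (F2), $\big|\int_Z(1_A-\bar F)\dv_ZV\,d\sigma\big|\le(1+Cd^{-1/2})P$. Proposition \ref{prop:cut}(ii) then gives
\begin{equation}\label{eq:flux}
\Big|\int_Z(F-\bar F)\dv_ZV\,d\sigma\Big|\le(1+C\ell\tau^{-1})P .
\end{equation}
We now apply \eqref{eq:equi} to $E=(F-\bar F)\nabla V$. The Poincar\'e inequality on $X$ and \eqref{eq:F} show that $\int_X(F-\bar F)^\sharp dx\le C\sqrt d\,P$. Therefore
$$
\int_X(\nabla^2E)^\sharp dx\le C(\tau^{-1}+\tau^{-3}\sqrt d)P\le C\tau^{-1}P ,
$$
and \eqref{eq:flux} becomes
$$
\theta\,\frac mn\,\Big|\int_XF\dv V\,dx\Big|\le(1+C\ell\tau^{-1})P .
$$
Put $G=QF$. Then $\int F\dv V\,dx=\int G\dv W\,dx$. Taking the supremum over $W$ yields
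\begin{equation}\label{eq:G}
\theta\,\frac mn\int_X|\nabla G|\,dx\le(1+C\ell\tau^{-1})P .
\end{equation}

\noindent{\bf Step 3: The lower bound.}
For bounded $\varphi$ and $0<u\le\tau^2$ we have $|\nabla e^{u\Delta}\varphi|\le Cu^{-1/2}\sup|\varphi|$. Integrating in $u$ and using duality gives $\|F-G\|_1\le C\tau\|\nabla F\|_1\le C\tau P$. For every $c\in\R$, the minimum in \eqref{eq:mu} is at most $\|F-c\|_1$. Using (F1) on $X$ and then \eqref{eq:G}, we obtain
$$
\mu\le\theta\inf_c\|G-c\|_1+C\tau P
\le\frac{\theta\sqrt d}{h(X)}\int_X|\nabla G|\,dx+C\tau P
\le\frac nm\,\frac{\sqrt d}{h(X)}\,\big(1+C\ell d^{-1/4}\big)P .
$$
Since $h(Z)=\sqrt d\,\inf_AP/\mu$, this is the lower bound in \eqref{eq:main}.

\smallskip\noindent{\bf Step 4: The upper bound.}
In this step we use the metric $g$ and write $\langle\cdot\rangle_Z$ and $\langle\cdot\rangle_X$ for averages. If $E$ does not depend on $d$, its rescaled second derivatives are $O(1/d)$. So \eqref{eq:equi} gives, uniformly on $\mathcal E_d$,
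$$
\langle\tr(\Pi E)\rangle_Z=\frac mn\langle\tr E\rangle_X+O(\ell/d).
$$
In particular, the normalized volume of $Z$ converges weakly to that of $X$.

Fix a smooth nonconstant function $\varphi$ on $X$ and $\epsilon>0$, and put $w=\sqrt{m/n}\,(|\nabla\varphi|^2+\epsilon^2)^{1/2}$. Taking $E=\nabla\varphi\otimes\nabla\varphi/(2w)$, we find
$$
\langle|\Pi\nabla\varphi|\rangle_Z\le\Big\langle\frac{|\Pi\nabla\varphi|^2}{2w}+\frac w2\Big\rangle_Z
=\Big\langle\frac mn\,\frac{|\nabla\varphi|^2}{2w}+\frac w2\Big\rangle_X+o(1)\le\langle w\rangle_X+o(1).
$$
By weak convergence, $\inf_c\langle|\varphi-c|\rangle_Z$ tends to $\inf_c\langle|\varphi-c|\rangle_X$. Thus (F1) on $Z$ gives
$$
\limsup_{d\to\infty}\ \sup_{\mathcal E_d}h(Z_d)\le\frac{\langle w\rangle_X}{\inf_c\langle|\varphi-c|\rangle_X}.
$$
Let $\epsilon\to0$ and take the infimum over $\varphi$. By (F1) on $X$, this is the upper bound in \eqref{eq:main}.
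\end{proof}

The exceptional probabilities are summable. By the Borel--Cantelli lemma, the conclusions of Theorem \ref{thm:main} hold almost surely for all but finitely many $d$, however the sections of different degrees are coupled.

\subsection{Plane curves}\label{sec:plane}
It remains to derive the numbers in Theorem A. In our normalization, $\C P^2$ has Ricci curvature $6g$. The L\'evy--Gromov inequality \cite[Appendix C]{Gr} bounds its Cheeger constant from below by that of the round $4$-sphere of radius $1/\sqrt2$, which is $3/\sqrt2$.

A geodesic ball of radius $\rho$ in $\C P^2$ occupies the fraction $\sin^4\rho$ of the volume, and its ratio of perimeter to volume is $4\cot\rho$. For $\sin^4\rho=\frac12$ this ratio is $4(\sqrt2-1)^{1/2}$, which is therefore an upper bound for $h(\C P^2)$. With $m/n=\frac12$, inequality \eqref{eq:main} becomes
$$
1.0606\ldots-o(1)=\frac3{2\sqrt2}-o(1)\ \le\ h(Z_d)\ \le\ \big(8(\sqrt2-1)\big)^{1/2}+o(1)=1.8203\ldots+o(1).
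$$
This completes the proof of Theorem A.

\end{document}
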